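\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
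\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\varinjlim}

\title{Borel-Moore Syntomic Homology and\\ Arithmetic Duality for Singular Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on any proper scheme over a finite field, the topological cyclic homology of perfect complexes is dual to that of bounded coherent complexes. For projective schemes over $\Z$ we prove the same modulo $(p,v_1)$, when $p\geq 5$. The singularities are arbitrary. In characteristic $p$ we deduce a motivic filtration on the topological cyclic homology of coherent sheaves. Its graded pieces are a Borel-Moore counterpart of syntomic cohomology. They receive a cycle map from higher Chow groups, and they extend Milne's duality theorem to singular schemes in all weights.
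\end{abstract}

\tableofcontents

\section{Introduction}
The cycle complexes of Bloch and Levine form a Borel-Moore homology theory, and are the graded pieces of a filtration on $G$-theory \cite{Lev}. Taylor \cite{Tay} recently recovered them from slices, and made them modules over the $\mathbb{A}^1$-invariant motivic cohomology of Bachmann-Elmanto-Morrow. One reason to want such a pairing of cohomology with homology is arithmetic duality. For smooth proper varieties over finite fields, duality at the characteristic is due to Milne \cite{Mil}. Jannsen-Saito-Zhao \cite{JSZ} treat complements of normal crossings divisors. For singular schemes, Geisser \cite{Gei} showed that the complex of zero-cycles is dualizing for \'etale sheaves, and Ren \cite{Ren} described it modulo $p^r$ by coherent duality. In mixed characteristic there are the $K$-theoretic Tate-Poitou duality of Blumberg-Mandell \cite{BlM} and the duality of Bhatt-Lurie for smooth proper $\Z_p$-schemes \cite{Bha}.

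The motivic cohomology of singular schemes constructed by Elmanto-Morrow \cite{EM} and Bouis \cite{Bou} is not $\mathbb{A}^1$-invariant. Its $p$-adic \'etale form is syntomic cohomology, the associated graded of topological cyclic homology. This detects nilpotents, whereas $G$-theory and cycle complexes do not. So cycle complexes cannot be its dual.

We show that the dual is still built from coherent sheaves, provided that one applies $\TC$ to them in place of $K$. D\'evissage fails for $\TC$, and this failure supplies exactly the missing groups.

\subsection{Summary of results}
Fix a prime $p$. Let $\Coh(X)$ be the bounded derived $\infty$-category of coherent sheaves, and put
\[\TC(X)=\TC(\Perf(X)),\qquad \TC^\BM(X)=\TC(\Coh(X)).\]
If $X$ is proper over $\Lambda=\F_p$ or $\Z$, the functor $(P,F)\mapsto R\Gamma(X,P\otimes F)$ induces a pairing
\begin{equation}\label{eq:pair}
\TC(X)\otimes\TC^\BM(X)\longrightarrow \TC(\Lambda).
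\end{equation}

\begin{theorem}[Duality]\label{thm:main}\leavevmode
\begin{enumerate}[(A)]
\item Let $X$ be proper over $\F_p$. The pairing \eqref{eq:pair} and the truncation $\TC(\F_p)\to\Z_p[-1]$ induce an equivalence
\[\TC(X)\simeq \Hom_{\Z_p}\big(\TC^\BM(X),\Z_p\big)[-1].\]
\item Let $X$ be projective over $\Z$, not necessarily flat. Let $p\geq5$, and let $V=\mathbb{S}/(p,v_1)$ be the Smith-Toda complex. Then $V_{2p-2}\TC(\Z)\cong\F_p$, and \eqref{eq:pair} induces isomorphisms
\[V_i\TC(X)\cong\Hom\big(V_{2p-2-i}\TC^\BM(X),\F_p\big),\qquad i\in\Z.\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Borel-Moore syntomic homology]\label{thm:fil}
Let $X$ be separated and of finite type over $\F_p$. There are $p$-complete complexes $\Z_p(n)^\BM(X)$, for $n\geq0$, with the following properties.
\begin{enumerate}
\item Filtration: $\TC^\BM(X)$ has an increasing filtration, exhaustive after $p$-completion, with $\Fil_{-1}=0$ and $\gr_n\simeq\Z_p(n)^\BM(X)[-2n]$.
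\item Functoriality: the filtration is covariant for proper maps and satisfies Zariski descent.
\item Duality: if $X$ is proper, there are perfect pairings of finite groups
\[H^{j+1}_{\mathrm{syn}}\big(X,\Z/p^r(n)\big)\times H_j\big(\Z_p(n)^\BM(X)/p^r\big)\longrightarrow\Z/p^r.\]
\item Local formula: write $\D$ for Grothendieck duality, and $L^n$, $Q^n$ for the derived functors of $\Omega^n$, $\Omega^n/d\Omega^{n-1}$. Then
\[\Z_p(n)^\BM(X)/p\simeq\fib\big(R\Gamma(X,\D Q^n)\to R\Gamma(X,\D L^n)\big)[n].\]
\item Cycle map: the cyclotomic trace $G\to\TC^\BM$ has a unique refinement to a map of filtered Zariski sheaves on $X$. In particular it induces maps
\[\mathrm{CH}_n(X,j)\longrightarrow H_{2n+j}\big(\Z_p(n)^\BM(X)\big).\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}\leavevmode
\begin{enumerate}
\item If $X$ is proper over $\F_p$, then $\TC$ of the singularity category $\Coh(X)/\Perf(X)$ is equivalent to its own $\Z_p$-linear dual.
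\item Let $(O,\mathfrak m)$ be a complete Noetherian local $\F_p$-algebra with finite residue field. Let $\Coh_{\mathfrak m}(O)$ consist of the bounded complexes with homology of finite length. For all $i\geq0$,
\[K_i(O;\Z/p^r)\cong\Hom\big(\TC_{-1-i}(\Coh_{\mathfrak m}(O);\Z/p^r),\Z/p^r\big).\]
\end{enumerate}
\end{corollary}

The results in mixed characteristic are weaker than one would like. We do not treat $p=2,3$ there, and we do not construct the filtration there. Our theorems are $p$-adic, and say nothing about finite generation of the higher Chow groups themselves.

\subsection{Notation and conventions}
Indexing is homological. A spectrum is \emph{$n$-connective} if $\pi_i=0$ for $i<n$, and \emph{$n$-truncated} if $\pi_i=0$ for $i>n$. Tensor products, quotients and $\Hom$ of spectra or complexes are derived. We write $E^\vee$ for the $\F_p$-linear dual, and $\T$ for the circle group.

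We use the Nikolaus-Scholze definition \cite{NS} at $p$. A cyclotomic spectrum is a spectrum $M$ with $\T$-action and an equivariant map $\varphi\colon M\to M^{tC_p}$, and $\TC(M)$ is the $p$-completion of
\[\fib\big(\varphi-\can\colon M^{h\T}\to (M^{tC_p})^{h\T}\big).\]
The choice of definition matters here, because $\THH(\Coh(X))$ is usually not bounded below.

\subsection{Outline}
\begin{enumerate}
\item[\S\ref{prelim}] We collect the facts we use about cyclotomic modules, coherent complexes and motivic filtrations.
\item[\S\ref{filtration}] We deduce Theorem \ref{thm:fil} and Corollary \ref{cor:main} from Theorem \ref{thm:main}(A).
\item[\S\ref{dualityA}] We prove a duality criterion for cyclotomic modules that need not be dualizable, and verify it for $\Perf$ and $\Coh$. This gives (A).
\item[\S\ref{dualityB}] We prove (B) by descent along $\Z\to\F_p$.
\end{enumerate}

\subsection{Acknowledgements}
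Several ideas are borrowed. The use of the ring $\F_p[\sigma,t]/(\sigma t)$ follows the treatment of duality by $F$-gauges in \cite{Bha}. Proposition \ref{prop:HH} is a form of the calculation of $\HH(\Coh(X))$ by Preygel \cite{Pre} and Ben-Zvi-Nadler-Preygel \cite{BZNP}. Proposition \ref{prop:segal} is a variant of Kaledin's noncommutative Cartier isomorphism \cite{Kal}; see \cite{Mat} for smooth and proper categories. Lemma \ref{lem:colimZ} uses the phenomenon that Hahn and Wilson \cite{HW} call canonical vanishing.

\section{Preliminaries}\label{prelim}

\subsection{Cyclotomic modules in characteristic $p$}
Put $R=\THH(\F_p)$. We recall the following from \cite[\S IV.4]{NS} and \cite[\S6]{BMS}. There are generators $\sigma$ and $t$, of degrees $2$ and $-2$, with
\[\pi_*R=\F_p[\sigma],\qquad \pi_*R^{h\T}=\Z_p[\sigma,t]/(\sigma t-p),\qquad \pi_*(R^{tC_p})^{h\T}=\Z_p[t^{\pm1}],\]
and $\can(t)=t$, $\varphi(\sigma)=t^{-1}$. Thus $\can(\sigma)=pt^{-1}$ and $\varphi(t)=pt$. The homotopy of $\TC(\F_p)$ is $\Z_p$ in degrees $0$ and $-1$, and its connective cover makes all of these objects and maps $\Z_p$-linear.

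For a $\T$-equivariant $R$-module $M$, the spectrum $M^{h\T}$ is $t$-complete, and
\begin{equation}\label{eq:basic}
M^{h\T}/t\simeq M,\qquad M^{h\T}[1/t]\simeq M^{t\T},\qquad M^{t\T}/p\simeq M^{tC_p}.
\end{equation}
No boundedness is needed for this \cite[Lemma IV.4.12]{NS}. We write $\overline M$ for the equivariant cofibre $M/\sigma$. The functor $\THH$ is symmetric monoidal from $\F_p$-linear stable categories to cyclotomic $R$-modules, and $\overline{\THH(\mathcal C)}$ is the Hochschild homology $\HH(\mathcal C)$ over $\F_p$.

\begin{definition}
For a cyclotomic $R$-module $M$, put
\[a(M)=M^{h\T}/p,\qquad b(M)=(M^{tC_p})^{h\T}/p.\]
We call $M$ \emph{Segal} if $\varphi$ induces an equivalence $M[1/\sigma]\simeq M^{tC_p}$.
\end{definition}

The module $R$ is Segal, by the formulas above.

\begin{lemma}\label{lem:ends}
We have $b(M)\simeq M^{tC_p}\simeq\overline M^{t\T}$, and $\can$ induces $a(M)[1/t]\simeq b(M)$. If $M$ is Segal, then $\varphi$ induces $a(M)[1/\sigma]\simeq b(M)$.
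\end{lemma}
\begin{proof}
Regard $M^{tC_p}$ as an equivariant $R$-module through $\varphi$. As $\varphi(t)$ is a unit times $p$, the first formula of \eqref{eq:basic} gives $b(M)\simeq M^{tC_p}$. The other two formulas, together with $\sigma t=p$, give the rest of the first sentence. Finally $a(M)[1/\sigma]\simeq M^{h\T}[1/\sigma]/t\simeq M[1/\sigma]$.
\end{proof}

\begin{lemma}\label{lem:colim}
Let $(N_j)$ be a filtered system of cyclotomic $R$-modules such that the $\overline N_j$ are uniformly bounded above. Then $\colim\TC(N_j)/p\simeq\TC(\colim N_j)/p$.
\end{lemma}
\begin{proof}
Tate constructions commute with filtered colimits that are uniformly bounded above. By Lemma \ref{lem:ends}, the functors $b$ and $(-)^{t\T}/p$ therefore commute with the given colimit. So does $a$, by the fibre sequence $\Sigma N_{h\T}\to N^{h\T}\to N^{t\T}$.
\end{proof}

\subsection{Coherent complexes}
Call $X$ \emph{admissible} if it is a proper $\F_p$-scheme, or a projective derived $\F_p$-scheme whose structure sheaf is bounded and coherent. The second case is needed only for \S\ref{dualityB}. For admissible $X$, the category of quasicoherent complexes has a perfect generator. The dualizing complex $\omega$ is bounded and coherent, and $\D=\underline{\Hom}(-,\omega)$ is an anti-equivalence of $\Coh(X)$. We also use the following facts.

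\begin{enumerate}[(C1)]
\item The category $\Coh(X)$ is the thick closure of one object $\cS$, and $B=\End(\cS)$ is \emph{smooth}, that is, perfect over $B\otimes_{\F_p}B^{\mathrm{op}}$. For schemes this is due to Rouquier \cite{Rou} and Lunts \cite[\S6]{Lun}. Lunts's argument covers the derived case as follows. Generation is tested on the reduced subscheme, so $\cS$ exists and $\cS\boxtimes\D\cS$ generates $\Coh(X\times X)$. The endomorphism algebra of this generator is $B\otimes B^{\mathrm{op}}$. Mapping it to the coherent complex $\Delta_*\omega$ gives the bimodule $B$.

\item For every $j$, there is a perfect complex $K_j$ on $X\times X$ and a map $K_j\to\Delta_*\cO_X$ with $j$-connective cofibre. For schemes see \cite[Theorem 4.1]{LN}. In the projective case, resolve by sums of line bundles.

\item Let $Y$ be a Noetherian scheme and $W\subset Y$ a closed subset. Then $\Coh_W(Y)\to\Coh(Y)\to\Coh(Y-W)$ is a localization sequence. By the Artin-Rees lemma, $\Coh_W(Y)\simeq\colim_Z\Coh(Z)$, where $Z$ runs through the closed subschemes supported in $W$.
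\end{enumerate}

The pairing $R\Gamma(P\otimes F)$ is the mapping complex from the dual of $P$ to $F$. By adjunction, it is therefore coherently natural for proper maps, with $P$ pulled back and $F$ pushed forward.

\subsection{Motivic filtrations}\label{ss:fil}
For an $\F_p$-scheme $X$, the spectrum $\TC(X)$ has a decreasing filtration with $\Fil^0=\TC(X)$ and graded pieces $\Z_p(n)(X)[2n]$ \cite{BMS}. On affine schemes it is $p$-completely left Kan extended from polynomial algebras, and $\Fil^n$ is $(n-1)$-connective \cite[Theorem 5.1]{AMMN}. The computation for smooth algebras in \cite[\S8]{BMS} then gives
\begin{equation}\label{eq:syn}
\Z_p(n)(X)/p\simeq\fib\big(1-C^{-1}\colon R\Gamma(X,L^n)\to R\Gamma(X,Q^n)\big)[-n].
\end{equation}
Here $Q^n$ is an $\cO_X$-module through the Frobenius $F$. Both $L^n$ and $Q^n$ are connective. By the Cartier isomorphism and induction, $Q^n$ is built by finitely many cofibres and extensions from the $L^i$ and $F_*L^i$ with $i\leq n$. So for $X$ of finite type, both have coherent homotopy sheaves.

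For $X$ of finite type over $\F_p$, let $\Fil_nG$ be Levine's filtration by dimension of support \cite{Lev}; compare \cite{Tay}. Its graded pieces are the complexes of $n$-dimensional cycles, and it satisfies localization. We use only the following consequence. Let $x\in X$ have closure $Z(x)$, of dimension $e$. Then the stalk $E_x$ at $x$ of the sections of $\Fil_nG$ with support in $Z(x)$ is $(e-n)$-connective. Indeed, $E_x$ realizes a simplicial spectrum built from supports of codimension at least $e-n$ in $\Delta^\bullet_{\kappa(x)}$.

\subsection{The integers}
Let $p\geq5$, so that $V$ is a homotopy commutative and associative ring spectrum. By B\"okstedt and Madsen \cite{BM} (see also \cite{AR}),
\[V_*\THH(\Z)=\Lambda_{\F_p}(\varepsilon,\lambda)\otimes\F_p[\mu],\qquad|\varepsilon|=|\lambda|=2p-1,\quad|\mu|=2p.\]
The generators can be chosen so that Connes' operator satisfies $d\varepsilon=\mu$ and $d\lambda=d\mu=0$. Moreover $\varphi(\mu)$ is a unit in $V_*\THH(\Z)^{tC_p}$.

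\begin{lemma}\label{lem:mu}
The class $\mu$ lifts to $V_{2p}\THH(\Z)^{h\T}$, and the lift maps to zero in $V_{2p}\THH(\Z)^{t\T}$.
\end{lemma}
\begin{proof}
After the differential $d^2=t\cdot d$, the homotopy fixed point spectral sequence becomes $\Lambda_{\F_p}(\lambda)\otimes\F_p[t,\mu]/(t\mu)$. Classes of positive filtration have degree at most $2p-3$, so $\mu$ survives. The Tate spectral sequence becomes $\Lambda_{\F_p}(\lambda)\otimes\F_p[t^{\pm1}]$, which has no class of degree $2p$ in nonnegative filtration.
\end{proof}

We fix such a lift and call it $\mu$ again.

\section{Filtration on $\TC^\BM$}\label{filtration}
In this section we assume Theorem \ref{thm:main}(A), whose proof does not depend on it. Put $E^\dagger=\Hom_{\Z_p}(E,\Z_p)[-1]$.

\subsection{The filtration and its graded pieces}
\begin{lemma}\label{lem:finite}
If $X$ is proper over $\F_p$, the homotopy groups of $\Z_p(n)(X)$, $\TC(X)$ and $\TC^\BM(X)$ are finitely generated over $\Z_p$. Moreover $\TC^\BM(X)\simeq\TC(X)^\dagger$.
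\end{lemma}
\begin{proof}
By \eqref{eq:syn}, the homotopy groups of $\Z_p(n)(X)/p$ are finite. The same holds for $\TC(X)/p$, since the connectivity of $\Fil^n$ tends to infinity. It then holds for $\TC^\BM(X)/p$ by duality. These spectra are $p$-complete, so finite generation and biduality follow.
\end{proof}

\begin{construction}
Let $X$ be separated of finite type, and choose a compactification $Y$, of dimension $d$. For $U\subset Y$ open, let $Z$ run through the closed subschemes of $Y$ disjoint from $U$. Write $\TC(Y,Z)$ for the fibre of $\TC(Y)\to\TC(Z)$.

By Proposition \ref{prop:HH} below, $\HH(\Coh(Z))$ is $d$-truncated for every such $Z$. So (C3) and Lemmas \ref{lem:colim} and \ref{lem:finite} give an equivalence, natural in $U$,
\[\TC^\BM(U)\simeq\Big(\colim_Z\TC(Y,Z)^\dagger\Big)^\wedge_p.\]
Define
\[\Fil_n\TC^\BM(U)=\Big(\colim_Z\big(\TC(Y,Z)/\Fil^{n+1}\big)^\dagger\Big)^\wedge_p,\qquad \Z_p(n)^\BM(U)=\gr_n\TC^\BM(U)[2n].\]
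\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:fil}(1)--(4)]
The connectivity of $\Fil^{n}\TC(Y,Z)$ tends to infinity uniformly in $Z$. So the filtration is exhaustive modulo $p$, which gives (1). For (3), take $Y=X$ and use Lemma \ref{lem:finite}.

For (4), let $Z_m$ be the infinitesimal neighbourhoods of $Y-U$, and let $E$ be $L^n$ or $Q^n$. We claim that
\[\{E_Y\otimes\cO_{Z_m}\}_m\longrightarrow\{E_{Z_m}\}_m\]
is a pro-isomorphism on each homotopy sheaf. For $L^n$, this follows from the transitivity filtration and the pro-vanishing of the positive exterior powers of the cotangent complexes of $Z_m/Y$ \cite[Theorem 4.4]{Mor}. It follows for $F_*L^n$ by Artin-Rees, and then for $Q^n$ by \S\ref{ss:fil}.

Grothendieck duality now gives
\[\colim_mR\Gamma(Z_m,E_{Z_m})^\vee\simeq\colim_m\Hom(\cO_{Z_m},\D E_Y)\simeq R\Gamma_{Y-U}(Y,\D E_Y).\]
The cofibre of the map from this to $R\Gamma(Y,E_Y)^\vee\simeq R\Gamma(Y,\D E_Y)$ is $R\Gamma(U,\D E_U)$. Dualizing \eqref{eq:syn} proves (4).

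Zariski descent follows from (4), as it can be checked modulo $p$ on graded pieces. For the same reason, a map of compactifications induces an equivalence of filtrations. Compactifications form a cofiltered system, so the filtration does not depend on $Y$. A proper map $X'\to X$ extends to a map $g\colon Y'\to Y$ of compactifications with $g^{-1}(X)=X'$. The filtered maps $\TC(Y,Z)\to\TC(Y',g^{-1}Z)$ then dualize to the pushforward. This proves (2).
\end{proof}

\begin{remark}
If $X$ is smooth of pure dimension $d$, then $\D L^n=\Omega^{d-n}[d]$, and $\D Q^n[-d]$ is the sheaf of closed $(d-n)$-forms. The fibre in (4) is then Milne's complex for $\Omega^{d-n}_{\log}[d]$, and for $r=1$ property (3) is his duality theorem.
\end{remark}

\subsection{The cycle map}
\begin{proof}[Proof of Theorem \ref{thm:fil}(5)]
Let $W\subset X$ be closed. The dualizing complex of a subscheme supported on $W$ is $(\dim W)$-truncated. Hence so is $R\Gamma_W(X,\D E)$, for $E=L^m$ or $Q^m$. By (4), the sections of $\gr_m\TC^\BM/p$ with support in $W$ are $(\dim W-m)$-truncated.

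Put $\mathcal G_m=\TC^\BM/\Fil_m$. By exhaustiveness and $p$-completeness, $R\Gamma_W(X,\mathcal G_m)$ is $(\dim W-m-1)$-truncated.

The sheaf $\Fil_nG$ has a finite filtration by dimension of support. Each graded piece is a sum, over points $x$, of the pushforward from $Z(x)$ of the constant sheaf $E_x$. The mapping spectrum from such a summand to $\mathcal G_m$ is
\[\Hom\big(E_x,R\Gamma_{Z(x)}(X,\mathcal G_m)\big),\]
which is $(-1)$-truncated for $m\geq n$, by \S\ref{ss:fil}. The spectrum of filtered maps $\Fil_\star G\to\mathcal G_\star$ is built from these by limits and extensions, so it is also $(-1)$-truncated. Hence the space of filtered refinements of the trace is contractible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), Lemma \ref{lem:finite} identifies $\TC(X)\to\TC^\BM(X)$ with the map $\TC(X)\to\TC(X)^\dagger$ given by the symmetric pairing $R\Gamma(P\otimes P')$. This map is its own transpose. So its cofibre $E$ satisfies $E^\dagger\simeq E[-1]$.

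For (2), apply Theorem \ref{thm:main}(A) to the finite schemes $\Spec O/\mathfrak m^j$. By (C3) and Lemma \ref{lem:colim}, the right hand side is $\varprojlim_j\TC_i(O/\mathfrak m^j;\Z/p^r)$. For $i\geq0$, the terms are the finite groups $K_i(O/\mathfrak m^j;\Z/p^r)$ \cite{HM}. Their limit is $K_i(O;\Z/p^r)$, by continuity of $K$-theory for $F$-finite complete Noetherian rings \cite{CMM}.
\end{proof}

\section{Duality A}\label{dualityA}
We prove Theorem \ref{thm:main}(A) for all admissible $X$.

\subsection{A criterion for cyclotomic duality}
\begin{theorem}\label{thm:crit}
Let $M\otimes_RN\to R$ be a map of cyclotomic $R$-modules. Suppose that
\begin{enumerate}[(i)]
\item $M$ is bounded below,
\item the induced map $\overline M\to\overline N^\vee$ is an equivalence, and
\item $N$ is Segal.
\end{enumerate}
Then $\TC(M)\to\Hom_{\Z_p}(\TC(N),\Z_p)[-1]$ is an equivalence.
\end{theorem}

\begin{proof}
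\emph{Step 1.} We show that
\begin{equation}\label{eq:step1}
M^{h\T}\simeq\Hom_{R^{h\T}}(N^{h\T},R^{h\T}).
\end{equation}
Both sides are $t$-complete, and modulo $t$ the map becomes $M\to\Hom_R(N,R)$. Both sides of this are $\sigma$-complete, by (i). Modulo $\sigma$ it is the equivalence (ii).

\emph{Step 2.} Put
\[f(N)=\fib\big((\can,\varphi)\colon a(N)\to b(N)\times b(N)\big).\]
We show that $\pi_{-1}f(R)\cong\F_p$, and that the pairing $a(M)\otimes f(N)\to f(R)$ identifies $\pi_ia(M)$ with $(\pi_{-1-i}f(N))^\vee$.

The ring $\pi_*a(R)=\F_p[\sigma,t]/(\sigma t)$ embeds in $\F_p[t^{\pm1}]^2$ by $t\mapsto(t,0)$ and $\sigma\mapsto(0,t^{-1})$. The cokernel is $\pi_{*-1}f(R)$. It has the basis
\[(1,0)=-(0,1),\qquad (t^{-j},0),\quad (0,t^j)\qquad(j\geq1).\]
Multiplication by $t^j$ and $\sigma^j$ takes the last two elements to $(1,0)$ and $(0,1)$, respectively. Thus $a(R)\simeq f(R)^\vee[-1]$.

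By (iii) and Lemma \ref{lem:ends}, $f(N)\simeq a(N)\otimes_{a(R)}f(R)$. Reducing \eqref{eq:step1} modulo $p$, we obtain
\[f(N)^\vee[-1]\simeq\Hom_{a(R)}\big(a(N),a(R)\big)\simeq a(M).\]

\emph{Step 3.} We show that the pairing into $\pi_0b(R)=\F_p$ identifies $\pi_ib(M)$ with $(\pi_{-i}b(N))^\vee$.

View $b(R)$ as the $R^{h\T}$-module $(R^{h\T}/\sigma)[1/t]$, through $\can$. It is self-dual, so $b(N)^\vee\simeq\Hom_{R^{h\T}}(N^{h\T},b(R))$. The cofibre of $R^{h\T}/\sigma\to b(R)$ has homotopy $\F_p[t^{\pm1}]/\F_p[t]$. The coefficient of $t^{-1}$ identifies it with
\[\Hom_{\Z_p}\big(R^{h\T}/\sigma,\mathbb{Q}_p/\Z_p\big)[2].\]
Applying $\Hom_{R^{h\T}}(N^{h\T},-)$ and \eqref{eq:step1} gives a cofibre sequence
\[\overline M^{h\T}\longrightarrow b(N)^\vee\longrightarrow\Hom_{\Z_p}\big(\overline N^{h\T},\mathbb{Q}_p/\Z_p\big)[2].\]
By (i) and (ii), $\overline N$ is bounded above. So the third term is bounded below, and vanishes once $t$ is inverted. Inverting $t$ turns the first term into $b(M)$ and leaves the second unchanged.

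\emph{Step 4.} Put $c(M)=\TC(M)/p$. As a lax monoidal functor, $c$ is the pullback of $a\to b\times b$ along the diagonal $b\to b\times b$. This gives long exact sequences
\begin{gather*}
\cdots\to\pi_{i+1}b(M)\xrightarrow{\partial}\pi_ic(M)\to\pi_ia(M)\xrightarrow{\varphi-\can}\pi_ib(M)\to\cdots,\\
\cdots\leftarrow\pi_{-1-i}b(N)\leftarrow\pi_{-1-i}c(N)\xleftarrow{\iota}\pi_{-1-i}f(N)\xleftarrow{\delta}\pi_{-i}b(N)\leftarrow\cdots.
\end{gather*}
For $M=N=R$, the maps $\partial$ and $\iota$ identify $\pi_0b(R)$ and $\pi_{-1}f(R)$ with $\pi_{-1}c(R)=\F_p$.

The pairings map the first sequence to the dual of the second, up to signs. For the two squares involving $c$, this is the linearity of $\partial$ and $\iota$. For the remaining square, take $x\in\pi_ia(M)$ and $y\in\pi_{-i}b(N)$. Then $\delta y$ is the boundary of $(y,y)$, so $x\cdot\delta y$ is, up to sign, the boundary of $(\can(x)y,\varphi(x)y)$. Hence
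\[\iota(x\cdot\delta y)=\pm\,\partial\big((\varphi-\can)(x)\cdot y\big).\]
Steps 2 and 3 and the five lemma give $c(M)\simeq c(N)^\vee[-1]$. The theorem follows by $p$-completeness.
\end{proof}

\subsection{Duality for Hochschild homology}
\begin{proposition}\label{prop:HH}
For admissible $X$, the pairing induces $\HH(\Perf(X))\simeq\HH(\Coh(X))^\vee$.
\end{proposition}

\begin{proof}
Choose a perfect generator $P$, with dual $P^*$, and a generator $\cS$ of $\Coh(X)$. Put
\[A=\End(P),\qquad B=\End(\cS),\qquad S=R\Gamma(X,P\otimes\cS)=\Hom(P^*,\cS).\]
Then $S$ is a perfect $\F_p$-complex, and the pairing is induced by $A\otimes B\to\End(S)$. We have $\End_A(S)\simeq B$, because $P^*$ generates the quasicoherent complexes. We have $\End_B(S)\simeq A$ by the Yoneda lemma, because $P^*$ lies in the thick closure of $\cS$.

For an $A$-bimodule $K$, define the $B$-bimodule
\[K^\sharp=\Hom_{A\otimes A^{\mathrm{op}}}(K,\End(S)).\]
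Evaluation $K\otimes K^\sharp\to\End(S)$ and the trace $\HH(\End(S))\simeq\F_p$ give a transformation of exact functors
\[\theta_K\colon\HH(A,K)\longrightarrow\HH(B,K^\sharp)^\vee.\]
We must show that $\theta_A$ is an equivalence.

For the free bimodule $K=A\otimes A$, the source is $A$ and the target is $(S^\vee\otimes_BS)^\vee\simeq\End_B(S)$. The map is the action of $A$ on $S$, which is an equivalence. So $\theta_K$ is an equivalence for all perfect $K$.

Identify $A$-bimodules with quasicoherent complexes on $X\times X$. Then $A$ corresponds to $\Delta_*\cO_X$, and $\End(S)$ to the bounded complex $\cS\boxtimes\D\cS$. Let $C_j$ be the $j$-connective cofibre given by (C2). The complex $\HH(A,C_j)=R\Gamma(X,\Delta^*C_j)$ is $(j-\dim X)$-connective. The complex $C_j^\sharp$ is $(c-j)$-truncated, for a constant $c$. Since $B$ is a perfect bimodule by (C1), $\HH(B,C_j^\sharp)$ is $(c'-j)$-truncated, for a constant $c'$.

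The cofibre of $\theta_A$ agrees with that of $\theta_{C_j}$ for every $j$. It is thus arbitrarily highly connective, and so is zero.
\end{proof}

\subsection{The Segal condition}
\begin{proposition}\label{prop:segal}
Let $B$ be a smooth $\F_p$-algebra spectrum with $\pi_iB=0$ for $i\gg0$. Then $\THH(B)$ is Segal.
\end{proposition}

\begin{proof}
For an $\F_p$-linear $B$-bimodule $Y$, consider the cyclic bar constructions over the sphere
\[T_1(B,Y)=|Y\otimes B^{\otimes\bullet}|,\qquad T_p(B,Y)=|(Y\otimes B^{\otimes\bullet})^{\otimes p}|.\]
In the second, the $p$ blocks are placed around one circle and are rotated by $C_p$. Its underlying spectrum is $\THH(B,Y^{\otimes_Bp})$. Both constructions are $R$-modules. The Tate diagonal gives a $\varphi$-semilinear map $T_1\to T_p^{tC_p}$, and hence a natural map
\[\varphi_{B,Y}\colon T_1(B,Y)[1/\sigma]\longrightarrow T_p(B,Y)^{tC_p}.\]
For $Y=B$ this is induced by the cyclotomic Frobenius \cite[\S III.3]{NS}. The target is exact in $Y$, because the cross terms arising from a cofibre sequence are induced from the trivial group; compare \cite[Proposition III.1.1]{NS}. As $B$ is smooth, it suffices to treat $Y=B\otimes_{\F_p}B$.

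Let $W$ be the complex underlying $B$. The inclusion $w\mapsto w\otimes1$ is a map of pairs $(\F_p,W)\to(B,B\otimes_{\F_p}B)$. For any $(B,\F_p)$-bimodule $W'$, inclusion induces
\[\THH(\F_p,W')\simeq\THH(B,W'\otimes_{\F_p}B).\]
Taking $W'=W$ and $W'=W^{\otimes_{\F_p}p}$ shows that our map of pairs is an equivalence on $T_1$ and on $T_p$. It remains to show that $\varphi_{\F_p,W}$ is an equivalence whenever $W$ is bounded above.

This holds for $W=\F_p$, because $R$ is Segal. By exactness it holds for perfect $W$. In general, write $W=\colim W_j$ as a filtered colimit of perfect complexes that are uniformly bounded above. Both $T_1$ and $T_p$ commute with this colimit. Let $C$ be the cofibre of
\[\colim T_p(\F_p,W_j)^{tC_p}\longrightarrow T_p(\F_p,W)^{tC_p}.\]
The equivariant cofibre $T_p(\F_p,W_j)/\sigma$ has underlying complex $W_j^{\otimes_{\F_p}p}$, so is uniformly bounded above. Hence $\can(\sigma)$ acts invertibly on the $R^{tC_p}$-module $C$. But $\can(\sigma)=pt^{-1}$ is zero in $\pi_2R^{tC_p}$. So $C=0$.
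\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(A), for admissible $X$]
Apply Theorem \ref{thm:crit} to $M=\THH(\Perf(X))$ and $N=\THH(\Coh(X))$. Condition (i) holds by Zariski descent, (ii) is Proposition \ref{prop:HH}, and (iii) follows from (C1) and Proposition \ref{prop:segal}.
\end{proof}

\section{Duality B}\label{dualityB}
Let $p\geq5$, and let $X$ be projective over $\Z$, of dimension $d$. Put
\[\Phi^n=\F_p^{\otimes_\Z(n+1)},\qquad X_n=X\times_{\Spec\Z}\Spec \Phi^n,\qquad N_n=\THH(\Coh(X_n)).\]
Then $X_\bullet$ is a simplicial derived scheme over $X$, and $N_\bullet$ is a simplicial cyclotomic $\THH(\Z)$-module under pushforward. The zeroth tensor factor makes each $X_n$ an admissible $\F_p$-scheme. The degeneracies respect this $\F_p$-structure, although the faces do not all do so.

\subsection{Descent}
\begin{lemma}\label{lem:tot}
We have $\TC(X)\simeq\mathrm{Tot}\,\TC(X_\bullet)$.
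\end{lemma}
\begin{proof}
The fibre $J$ of $\THH(\Z)\to R$ is connective. The fibre of $\THH(X)\to\mathrm{Tot}_n\THH(X_\bullet)$ is $\THH(X)\otimes J^{\otimes(n+1)}$, with tensor products over $\THH(\Z)$.

For an $R$-module $E$, the map $E\otimes J\to E$ is null. Each Postnikov truncation of $\THH(X)/p$ is a finite extension of $R$-modules. So the tower of fibres, taken modulo $p$, is pro-zero in each degree. It is also uniformly bounded below. Homotopy orbits and fixed points commute with limits of such towers, and hence so does $\TC/p$.
\end{proof}

\begin{lemma}\label{lem:real}
The map $|N_\bullet|\to\THH(\Coh(X))$ is an equivalence modulo $p$.
\end{lemma}
\begin{proof}
Choose a generator $\cS$ of $\Coh(X_0)$. Its pushforwards along the degeneracies generate the $\Coh(X_n)$, and their endomorphisms form a simplicial algebra $B_\bullet$. Its pushforward to $X$ generates the complexes supported over $p$; let $B$ be the endomorphism algebra of that pushforward. By (C3), $\THH(B)/p\simeq\THH(\Coh(X))/p$. As $\THH$ preserves geometric realizations of algebras, it suffices to prove $|B_\bullet|\simeq B$.

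The complex $B$ is bounded above, and is a module over $\Phi^1=\F_p\otimes_\Z\F_p$. Quasicoherent complexes on $X_n$ are $\Phi^n$-modules in those on $X$. Therefore
\[B_n\simeq\Hom_{\Phi^n\otimes_\Z\Phi^n}(\Phi^n,B)\simeq\Hom_{\Phi^1}(\F_p\otimes_{\Phi^n}\F_p,B).\]
The cosimplicial ring $\F_p\otimes_{\Phi^\bullet}\F_p$ is the Amitsur complex of $\Phi^1\to\F_p$. This map has $1$-connective fibre, so the map from $\Phi^1$ to the $n$th partial totalization has $(n+1)$-connective fibre. Thus the cofibre of $\mathrm{sk}_n|B_\bullet|\to B$ is $(c-n)$-truncated for a constant $c$, and vanishes in the colimit.
\end{proof}

\subsection{Passing to $\TC$}
The functor $\TC$ need not commute with the realization in Lemma \ref{lem:real}. We show that it does after smashing with $V$. For a $\T$-equivariant $\THH(\Z)$-module $N$, the class $\mu$ of Lemma \ref{lem:mu} gives a natural equivariant self-map of $V\otimes N$.

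\begin{lemma}\label{lem:colimZ}
Let $(E_j)$ be a filtered system of cyclotomic $\THH(\Z)$-modules such that the $(V\otimes E_j)/\mu$ are uniformly bounded above. Then $V\otimes\TC$ commutes with its colimit.
\end{lemma}
\begin{proof}
Let $H$ be $C_p$ or $\T$, and let $C$ be the cofibre of
\[\colim\,(V\otimes E_j)^{tH}\longrightarrow(V\otimes\colim E_j)^{tH}.\]
By hypothesis, $\mu$ acts invertibly on $C$. By Lemma \ref{lem:mu}, it acts as zero on the homotopy of the source and of the target, so $\mu^2$ kills $\pi_*C$. Hence $C=0$. By the norm sequence, $V\otimes(-)^{h\T}$ commutes with the colimit as well.

It remains to treat $V\otimes((-)^{tC_p})^{h\T}$. Let $Y$ be any $\T$-equivariant module over $\THH(\Z)^{tC_p}$, and let $\THH(\Z)$ act on it through $\varphi$. On $V_*Y$, the class $\mu$ is invertible, and
\[d(\varepsilon y)+\varepsilon\,dy=\mu y.\]
So $d$ is exact, and the homotopy fixed point spectral sequence gives $V_*(Y^{h\T})=\ker(d\colon V_*Y\to V_{*+1}Y)$. This commutes with filtered colimits in $Y$. The case $H=C_p$ above completes the proof.
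\end{proof}

Let $C_n$ be the total cofibre of the $n$-cube of degeneracies ending at $N_n$. It is a cyclotomic $R$-module, and $\mathrm{sk}_n/\mathrm{sk}_{n-1}$ of $|N_\bullet|$ is $C_n[n]$.

\begin{lemma}\label{lem:bounds}
The complex $\overline C_n[n]$ is $d$-truncated. If $X=\Spec\Z$ and $n\geq1$, then $\TC(C_n)[n]/p$ is $(-2)$-truncated.
\end{lemma}
\begin{proof}
The $n$-cube of codegeneracies starting at $\Phi^n$ is strongly cocartesian in commutative ring spectra, since its directions merge distinct consecutive pairs of tensor factors. Each of its maps is split surjective and bijective on $\pi_0$, so has $1$-connective fibre. These properties persist after tensoring with $\cO_X$, and then after applying $\HH$ over $\F_p$.

The total fibre of a strongly cocartesian cube of commutative rings is the tensor product of the fibres of its initial maps. Hence the total fibre of the cube formed by the $\HH(\Perf(X_m))$ is $(n-d)$-connective. Proposition \ref{prop:HH} gives the first statement.

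Likewise, each $m$-dimensional subcube of the cube starting at $\Phi^n$ has $m$-connective total fibre. For such an $n$-cube of connective ring spectra, with $n\geq1$, the total fibre in $K$-theory is $(n+1)$-connective \cite[Theorem 3.2.2.1]{DGM}. All our rings have $\pi_0=\F_p$, so by the Dundas-Goodwillie-McCarthy theorem \cite{DGM} the same bound holds for $\TC/p$. By (A), $\TC(C_n)/p$ is $(-n-2)$-truncated.
\end{proof}

\begin{proposition}\label{prop:real}
We have $|V\otimes\TC^\BM(X_\bullet)|\simeq V\otimes\TC^\BM(X)$.
\end{proposition}
\begin{proof}
The ring $V_*R$ is $\F_p[\sigma]$ modulo nilpotents. The image of $\mu$ in it is not nilpotent, since its Frobenius is a unit in the nonzero ring $V_*R^{tC_p}$. So $\mu$ is a unit in $V_*R[1/\sigma]$.

By Lemma \ref{lem:bounds}, the map $V_*(C_n[n])\to V_*(C_n[n])[1/\sigma]$ is bijective above a degree independent of $n$. Hence the spectra $(V\otimes C_n[n])/\mu$ are uniformly bounded above. The same then holds for the skeleta of $|N_\bullet|$. Apply Lemmas \ref{lem:colimZ} and \ref{lem:real}.
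\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(B)]
The integral homology of $V$ is an exterior algebra over $\F_p$ on a class $\varepsilon$ of degree $2p-1$. So for a $\Z$-module spectrum $E$ there is a natural exact sequence, compatible with products,
\begin{equation}\label{eq:V}
0\to\varepsilon\cdot\pi_{*-2p+1}(E/p)\to V_*E\to\pi_*(E/p)\to0.
\end{equation}

First take $X=\Spec\Z$. By Proposition \ref{prop:real}, Lemma \ref{lem:bounds} and \eqref{eq:V}, the pushforward $V\otimes\TC(\F_p)\to V\otimes\TC(\Z)$ has $(2p-3)$-truncated cofibre. It thus induces an isomorphism
\[\F_p\cong\varepsilon\cdot\pi_{-1}(\TC(\F_p)/p)=V_{2p-2}\TC(\F_p)\xrightarrow{\ \sim\ }V_{2p-2}\TC(\Z).\]

Now let $X$ be arbitrary, and write $I$ for Brown-Comenetz duality. This isomorphism and the pairings into $\TC(\Z)$ define a map of coaugmented cosimplicial spectra
\[V\otimes\TC(X_\bullet)\longrightarrow I\big(V\otimes\TC^\BM(X_\bullet)\big)[2p-2].\]
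In cosimplicial degree $n\geq0$, the pairing factors through $\TC(\F_p)$. By \eqref{eq:V}, and by (A) for the admissible scheme $X_n$, the map is an equivalence in that degree. By Lemma \ref{lem:tot} and Proposition \ref{prop:real}, both sides are limit diagrams. Totalizing gives
\[V\otimes\TC(X)\simeq I\big(V\otimes\TC^\BM(X)\big)[2p-2].\qedhere\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMMN} B. Antieau, A. Mathew, M. Morrow, T. Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).
\bibitem{AR} C. Ausoni, J. Rognes, \emph{Algebraic $K$-theory of the first Morava $K$-theory}, J. Eur. Math. Soc. 14 (2012).
\bibitem{BZNP} D. Ben-Zvi, D. Nadler, A. Preygel, \emph{Integral transforms for coherent sheaves}, J. Eur. Math. Soc. 19 (2017).
\bibitem{Bha} B. Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, Princeton, 2022.
\bibitem{BMS} B. Bhatt, M. Morrow, P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).
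\bibitem{BlM} A. Blumberg, M. Mandell, \emph{$K$-theoretic Tate-Poitou duality and the fiber of the cyclotomic trace}, Invent. Math. 221 (2020).
\bibitem{BM} M. B\"okstedt, I. Madsen, \emph{Topological cyclic homology of the integers}, Ast\'erisque 226 (1994).
\bibitem{Bou} T. Bouis, \emph{Motivic cohomology of mixed characteristic schemes}, preprint, 2024.
\bibitem{CMM} D. Clausen, A. Mathew, M. Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. 34 (2021).
\bibitem{DGM} B. Dundas, T. Goodwillie, R. McCarthy, \emph{The Local Structure of Algebraic $K$-Theory}, Springer, 2013.
\bibitem{EM} E. Elmanto, M. Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, preprint, 2023.
\bibitem{Gei} T. Geisser, \emph{Duality via cycle complexes}, Ann. of Math. 172 (2010).
\bibitem{HW} J. Hahn, D. Wilson, \emph{Redshift and multiplication for truncated Brown-Peterson spectra}, Ann. of Math. 196 (2022).
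\bibitem{HM} L. Hesselholt, I. Madsen, \emph{On the $K$-theory of finite algebras over Witt vectors of perfect fields}, Topology 36 (1997).
\bibitem{JSZ} U. Jannsen, S. Saito, Y. Zhao, \emph{Duality for relative logarithmic de Rham-Witt sheaves and wildly ramified class field theory over finite fields}, Compos. Math. 154 (2018).
\bibitem{Kal} D. Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne-Illusie}, Pure Appl. Math. Q. 4 (2008).
\bibitem{Lev} M. Levine, \emph{Techniques of localization in the theory of algebraic cycles}, J. Algebraic Geom. 10 (2001).
\bibitem{LN} J. Lipman, A. Neeman, \emph{Quasi-perfect scheme-maps and boundedness of the twisted inverse image functor}, Illinois J. Math. 51 (2007).
\bibitem{Lun} V. Lunts, \emph{Categorical resolution of singularities}, J. Algebra 323 (2010).
\bibitem{Mat} A. Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. 24 (2020).
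\bibitem{Mil} J. S. Milne, \emph{Values of zeta functions of varieties over finite fields}, Amer. J. Math. 108 (1986).
\bibitem{Mor} M. Morrow, \emph{Pro unitality and pro excision in algebraic $K$-theory and cyclic homology}, J. Reine Angew. Math. 736 (2018).
\bibitem{NS} T. Nikolaus, P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).
\bibitem{Pre} A. Preygel, \emph{Thom-Sebastiani and duality for matrix factorizations}, preprint, 2011.
\bibitem{Ren} F. Ren, \emph{Bloch's cycle complex and coherent dualizing complexes in positive characteristic}, preprint, 2021.
\bibitem{Rou} R. Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008).
\bibitem{Tay} S. G. Taylor, \emph{Motivic Borel-Moore homology is Borel-Moore motivic homology}, preprint, 2026.
\end{thebibliography}
\end{document}
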